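\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\Leb}{\mathrm{Leb}}

\numberwithin{equation}{section}

\begin{document}
\title[$L^q$-spectra of overlapping self-affine sponges]{$L^q$-spectra and box dimensions of overlapping self-affine sponges: closed forms, for almost all parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

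\subjclass[2020]{Primary 28A80}
\keywords{$L^q$-spectra, box dimension, self-affine sponges, overlaps, transversality, closed form expression.}

\begin{abstract}
Banaji recently found a self-affine set, generated by diagonal matrices, whose box dimension does not exist. We prove that this behaviour is exceptional. Take any diagonal self-affine system in $\R^d$, keep its translations, and rescale the contraction ratios along each axis. Then for almost every choice of the $d$ scaling factors the attractor has a box dimension, and every self-affine measure on it has an $L^q$-spectrum for $0\le q\le 1$. No separation condition and no bound on the contraction ratios are needed. The same holds in every non-degenerate analytic family with independent parameters for the axes, and there we give a closed form in terms of iterated mixed norms. The proof replaces transversality by a Kakeya-type estimate of Zahl for plane curves.
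\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

Let $\Lambda=\{1,\dots,N\}$ and let $\Psi=\{\psi_i\}_{i\in\Lambda}$ be an \textit{iterated function system (IFS)} of invertible affine contractions of $\R^d$. Given a positive probability vector $p=(p_i)_{i\in\Lambda}$, the equations
$$
X=\bigcup_{i\in\Lambda}\psi_i(X),\qquad \mu=\sum_{i\in\Lambda}p_i\cdot\mu\circ\psi_i^{-1}
$$
determine a non-empty compact set $X$, the \textit{self-affine set}, and a probability measure $\mu$ with support $X$, the \textit{self-affine measure}. When all the linear parts are diagonal, $X$ is called a \textit{sponge}, or a \textit{carpet} if $d=2$.

One part of the dimension theory of these sets looks for conditions under which the dimension takes the largest possible value, given by the affinity dimension. Falconer \cite{F88} and Solomyak \cite{S98} proved that it does so for almost all translations if the matrices have norm less than $1/2$. Explicit conditions are now known for strongly irreducible systems \cite{BHR19,LPZ26}. For sponges they were found by Rapaport \cite{R23,R26}, following Hochman's work \cite{H14} and the solution of the exact overlaps conjecture on the line \cite{O26,KK26}. His main hypothesis is that the systems induced on the axes have no exact overlaps.

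The other part concerns systems in which several maps act identically on some axes, so that cylinders share rows or columns. It began with Bedford \cite{B84} and McMullen \cite{M84} and was continued in \cite{LG92,KP96,FW05,B07,F12,FJ21,K23}, under various separation conditions. Fraser and Shmerkin \cite{FS16} and Pardo-Sim\'on \cite{P19} allowed the columns or rows of a planar carpet to slide over one another. Box dimensions of such sets are usually computed together with the following quantity.

For $\delta>0$ let $\mathcal M_\delta$ be the partition of $\R^d$ into half-open $\delta$-mesh cubes. For a compactly supported finite measure $\nu$ and $q\geq0$ put
$$
\mathcal D^q_\delta(\nu)=\sum_{Q\in\mathcal M_\delta:\ \nu(Q)>0}\nu(Q)^q.
$$

\begin{definition}
The \emph{upper and lower $L^q$-spectra} $\overline\tau_\nu(q)$ and $\underline\tau_\nu(q)$ are the upper and lower limits of $\log\mathcal D^q_\delta(\nu)/\log(1/\delta)$ as $\delta\to0$. When they agree we say that the \emph{$L^q$-spectrum} $\tau_\nu(q)$ exists.
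\end{definition}

At $q=0$ these are the upper and lower box dimensions of the support. For self-similar measures $\tau_\mu(q)$ always exists \cite{PS00}, and Barral and Feng \cite{BF21} computed it for $0<q<1$ on the line under exponential separation. For carpets with the rectangular open set condition it was determined by Feng and Wang \cite{FW05} and Fraser \cite{F16}. After the counterexamples in \cite{FLMY21}, Qiu and Wang \cite{QW23} found a closed form for all such carpets, including graph-directed ones with rotations. It is an extremum of $x+y$ along a curve such as $\sum_ip_i^qa_i^xb_i^y=1$. In higher dimensions Kolossv\'ary \cite{K23} obtained a variational formula, assuming that the distinct maps in the relevant coordinate projections are separated.

Behind these results stood a folklore problem, which was widely expected to have a positive answer.

\begin{question}[see {\cite[Question 1.5]{BKK26}}]\label{que}
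Does every self-affine set have a box dimension?
\end{question}

Banaji \cite{B26} has just answered it in the negative. His example is a sponge in $\R^3$ whose cylinders share rows and also overlap heavily inside them. This combination is not covered by the works above, and two questions arise.\vspace{0.2cm}

\textit{$\bullet$ Is the failure exceptional among systems with the same translations and the same shared rows?}

\textit{$\bullet$ If so, what is the closed form for the box dimension and the $L^q$-spectrum?}\vspace{0.2cm}

The purpose of this paper is to answer both, in every dimension and for $0\le q\le 1$. Given any diagonal IFS, we multiply all its contraction ratios along the $j$-th axis by a number $t_j$. This keeps the translations and the shared rows. We prove that the box dimension and the $L^q$-spectra exist for almost every $(t_1,\dots,t_d)$. Under a mild non-degeneracy condition their value is obtained by minimising $s_1+\dots+s_d$ subject to $d$ explicit inequalities, and then maximising over the orderings of the axes.

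The difficulty is the following. Follow a word until the shortest side of its cylinder has length $\delta$. The cylinders in one row may then cover that row many times. Their offsets are far smaller than their length but can be far larger than $\delta$, so they fill gaps that the remaining letters leave open. The dimension theorems in \cite{H14,O26,KK26,R23,R26} do not tell us how these offsets are distributed, and in Banaji's example their distribution depends on Diophantine approximation. For Bernoulli convolutions, fine-scale questions of this kind have been studied by transversality methods \cite{PS00b,PR15}. But transversality fails in general for the families considered here.

We use instead the fact that two points with different codings, viewed as functions of the parameter, can be tangent only to bounded order. This weak form of transversality goes back to Hochman \cite{H14}. Zahl's theorem \cite{Z23} on unions of plane curves turns it into an estimate at all exponential scales. We prove a pointwise, conditional version of that estimate, which can be applied to one axis after another. The resulting bound (Proposition \ref{propkey}) plays the role of the kernel bounds for typical projections and typical translations in \cite{FH97,JPS07,FLM23}.

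\vspace{0.2cm}
\noindent\textit{Basic setting and notations.}
\vspace{0.2cm}

Write $[d]=\{1,\dots,d\}$. For $j\in[d]$ let $U_j\subseteq\R^{k_j}$ be a connected open set, and for $i\in\Lambda$ let $\lambda_{i,j},a_{i,j}:U_j\to\R$ be real analytic, with $0<|\lambda_{i,j}|<1$. For $t=(t_1,\dots,t_d)\in U:=U_1\times\dots\times U_d$ put
$$
\psi^t_{i,j}(\xi)=\lambda_{i,j}(t_j)\,\xi+a_{i,j}(t_j),\qquad
\psi_i^t(\xi_1,\dots,\xi_d)=\big(\psi^t_{i,1}(\xi_1),\dots,\psi^t_{i,d}(\xi_d)\big).
$$
We call $\Psi^t=\{\psi^t_i\}_{i\in\Lambda}$, $t\in U$, an \textit{analytic diagonal family}. Its self-affine sets and measures are denoted by $X^t$ and $\mu^t=\mu^t_p$.

For a finite word $w$ over $\Lambda$, the symbols $\psi^t_w$, $\psi^t_{w,j}$ denote compositions and $\lambda_{w,j}$, $p_w$ denote products. The \textit{type} of $w$ is the vector in $\mathbb Z^\Lambda$ that counts the occurrences of each letter. It determines $|w|$, $\lambda_{w,j}$ and $p_w$. For $\omega\in\Lambda^{\N}$ let
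\begin{equation}\label{epi}
\pi_j(t_j,\omega)=\sum_{n\ge1}\lambda_{\omega_1\cdots\omega_{n-1},j}(t_j)\,a_{\omega_n,j}(t_j),\qquad \pi^t(\omega)=\big(\pi_j(t_j,\omega)\big)_{j\in[d]}.
\end{equation}
For words $u,v$ of equal length write $u\sim_jv$ if $\psi^t_{u,j}=\psi^t_{v,j}$ for all $t\in U$. For $S\subseteq[d]$ write $u\sim_Sv$ if $u\sim_jv$ for all $j\in S$. Let $\Lambda_S$ be the set of $\sim_S$-classes of letters, so that $\Lambda_\emptyset=\{\Lambda\}$. These partitions record the shared rows.

\begin{definition}\label{defnd}
An analytic diagonal family is \emph{non-degenerate} if for all $j\in[d]$ and $\omega,\omega'\in\Lambda^{\N}$,
$$
\pi_j(\cdot,\omega)\equiv\pi_j(\cdot,\omega')\quad\Longrightarrow\quad \omega_n\sim_j\omega'_n\ \text{ for all }n.
$$
It is \emph{weakly non-degenerate} if for all $j$, $\omega,\omega'$ and all words $u,v$ of the same type,
$$
\pi_j(\cdot,u\omega)\equiv\pi_j(\cdot,v\omega')\quad\Longrightarrow\quad u\sim_jv.
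$$
\end{definition}

The first condition is the one in \cite{H14}, imposed on each axis after identical maps have been merged. It implies the second. Both allow arbitrary overlaps at individual parameters.

Logarithms are natural. We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of the scale $\delta$. Since $(y+y')^q\le y^q+y'^q$ for $q\in[0,1]$, the sum $\mathcal D^q_\delta(\nu)$ is subadditive in $\nu$, and it changes by a bounded factor when $\delta$ does.

\section{Results}\label{sec2}

This section contains the statements, and the proofs follow in Sections \ref{sec3}--\ref{sec6}. We begin with two ways of deforming a given diagonal IFS, with ratios $\lambda_{i,j}$ and translations $a_{i,j}$.

Its \textit{scaling family} is
$$
\psi^t_{i,j}(\xi)=t_j\lambda_{i,j}\,\xi+a_{i,j},\qquad t_j\in U_j=\big(0,\,1/\max\nolimits_i|\lambda_{i,j}|\big).
$$
In its \textit{translation family} the ratios are fixed, and each distinct map on the $j$-th axis receives its own free translation. Here $U_j=\R^{k_j}$, where $k_j$ is the number of these maps.

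\begin{proposition}\label{prop1}
\emph{(a).} Every scaling family is weakly non-degenerate.

\emph{(b).} The scaling family is non-degenerate if
\begin{equation}\label{ered}
a_{i,j}=a_{i',j}\ \Longrightarrow\ \lambda_{i,j}=\lambda_{i',j}\qquad\text{for all }i,i'\in\Lambda,\ j\in[d].
\end{equation}

\emph{(c).} The translation family is non-degenerate if $|\lambda_{i,j}|<1/2$ for all $i,j$.
\end{proposition}

In Section \ref{sec3} we define a number $\gamma(t,q)$ by a finite-dimensional optimisation. It depends only on $q$, $p$, the ratios $|\lambda_{i,j}(t_j)|$ and the partitions $\Lambda_S$. Let $\gamma_m(t,q)$ be the same number for the $m$-th iterate $\{\psi^t_u\}_{u\in\Lambda^m}$ with weights $(p_u)$, and put $\chi_*(t)=-\log\max_{i,j}|\lambda_{i,j}(t_j)|$. Our main result is the following.

\begin{theorem}\label{thmain1}
Let $\Psi^t$, $t\in U$, be an analytic diagonal family.
\begin{itemize}
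\item[(a).] For all $t$, $p$, $m$ and $q\in[0,1]$ we have $\overline\tau_{\mu^t}(q)\le\gamma_m(t,q)$.
\item[(b).] Suppose that the family is weakly non-degenerate. Then there is a set $U^*\subseteq U$ of full Lebesgue measure such that for all $t\in U^*$, all $p$ and all $q\in[0,1]$, the spectrum $\tau_{\mu^t}(q)$ exists and
$$
0\le\gamma_m(t,q)-\tau_{\mu^t}(q)\le\frac{N\log(m+1)}{m\,\chi_*(t)}\qquad\text{for all }m\ge1.
$$
\item[(c).] If the family is non-degenerate, then $\tau_{\mu^t}(q)=\gamma(t,q)$ for these $t$, $p$ and $q$. In particular $\dim_BX^t=\gamma(t,0)$.
\end{itemize}
\end{theorem}

Thus, for sponges, Question \ref{que} has a positive answer almost everywhere in every scaling family.

\begin{corollary}\label{cor1}
Let $\Psi$ be any diagonal IFS on $\R^d$ and let $\Psi^t$ be its scaling family. For almost every $t\in U$, the set $X^t$ has a box dimension and every self-affine measure of $\Psi^t$ has an $L^q$-spectrum for $0\le q\le1$. If \eqref{ered} holds, these equal $\gamma(t,0)$ and $\gamma(t,q)$.
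\end{corollary}

\vspace{0.2cm}
\noindent\textit{Closed forms.}
\vspace{0.2cm}

Fix $t$ and omit it from the notation. Let $\emptyset\ne A\subseteq[d]$ and $\beta\in[0,1]^A$. List $A=\{j_1,\dots,j_n\}$ so that $\beta_{j_1}\ge\dots\ge\beta_{j_n}$, and put $J_i=\{j_1,\dots,j_i\}$ and $J_0=\emptyset$. For a positive vector $z=(z_C)_{C\in\Lambda_A}$ set $z^{(n)}=z$, and for $i=n,\dots,1$ set
\begin{equation}\label{enorm}
z^{(i-1)}_C=\Big(\sum_{C'\in\Lambda_{J_i}:\ C'\subseteq C}\big(z^{(i)}_{C'}\big)^{1/\beta_{j_i}}\Big)^{\beta_{j_i}},\qquad C\in\Lambda_{J_{i-1}}.
\end{equation}
When $\beta_{j_i}=0$ the right side means the maximum. The \textit{mixed norm} of $z$ is $\|z\|_{A,\beta}=z^{(0)}_\Lambda$. It does not depend on how ties are ordered. For $s\in\R^d$ define
$$
Z_A(\beta,s)=\Big\|\Big(p(C)^q\prod_{j\in A}|\lambda_{C,j}|^{s_j+\beta_j-1}\Big)_{C\in\Lambda_A}\Big\|_{A,\beta},
$$
where $p(C)=\sum_{i\in C}p_i$ and $\lambda_{C,j}$ is the common value of $\lambda_{i,j}$ for $i\in C$.

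For a permutation $\sigma$ of $[d]$ write $A_k=\{\sigma(k),\dots,\sigma(d)\}$. Let $\mathcal B_\sigma$ be the set of all $\bb=(\beta^1,\dots,\beta^d)$ such that
\begin{equation}\label{ebeta}
\beta^k\in[q,1]^{A_k},\qquad \beta^k_j\ge\beta^{k+1}_j\quad\text{for }k<d\text{ and }j\in A_{k+1}.
\end{equation}

\begin{theorem}\label{thmain2}
For $q\in[0,1]$,
$$
\gamma(q)=\max_\sigma\ \inf\big\{s_1+\dots+s_d:\ s\in\R^d,\ \bb\in\mathcal B_\sigma,\ Z_{A_k}(\beta^k,s)\le1\text{ for all }k\in[d]\big\}.
$$
\end{theorem}

The infimum may be $-\infty$ for some $\sigma$. When the maps share their linear part, $\sigma$ and $s$ can be eliminated.

\begin{corollary}\label{cor2}
Suppose that $|\lambda_{i,j}|=e^{-\alpha_j}$ for all $i,j$, where $\alpha_1\ge\dots\ge\alpha_d$. Put $A_k=\{k,\dots,d\}$, $\ell_1=1/\alpha_1$, and $\ell_k=1/\alpha_k-1/\alpha_{k-1}$ for $k\geq 2$. Then
$$
\gamma(q)=\min_{\bb\in\mathcal B_{\mathrm{id}}}\ \sum_{k=1}^d\ell_k\Big(\log\big\|\big(p(C)^q\big)_{C}\big\|_{A_k,\beta^k}+\sum_{j\in A_k}(1-\beta^k_j)\,\alpha_j\Big).
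$$
\end{corollary}

\begin{remarks}
(a). The exceptional set cannot be removed. Banaji's system has a common linear part, so it satisfies \eqref{ered}. The parameter $t=(1,1,1)$ is exceptional in its scaling family.

(b). If all $\beta^k_j=1$, the constraints read $\sum_{C\in\Lambda_{A_k}}p(C)^q\prod_{j\in A_k}|\lambda_{C,j}|^{s_j}\le1$. These are the sums that occur for separated systems in \cite{K23,QW23}. The exponents $\beta^k_j<1$ account for overcrowded rows, and the monotonicity in \eqref{ebeta} accounts for the offsets described in Section \ref{sec1}. Nested sums like \eqref{enorm} are familiar from the Hausdorff dimension of sponges \cite{KP96}.

(c). An axis on which the distinct maps are strongly separated needs no parameter, since the constant family satisfies Definition \ref{defnd} there.

(d). We do not treat $q>1$, graph-directed systems, or maps that permute the axes. A permutation makes different axes depend on the same parameter, whereas Proposition \ref{propkey} uses their independence.
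\end{remarks}

Proposition \ref{prop1} is proved in Section \ref{sec3}. Theorem \ref{thmain2} and the corollaries are proved in Section \ref{sec4}. The proof of Theorem \ref{thmain1} occupies Sections \ref{sec5} and \ref{sec6}, and Section \ref{sec7} gives two examples.

\section{Variational functions}\label{sec3}

We first check the non-degeneracy of the two basic families.

\begin{proof}[Proof of Proposition \ref{prop1}]
(a). In a scaling family, \eqref{epi} is a power series in $t_j$. The terms of degree less than $|u|$ in $\pi_j(t_j,u\omega)$ form the polynomial $\psi^t_{u,j}(0)$. Let $u,v$ have the same type and suppose $\pi_j(\cdot,u\omega)\equiv\pi_j(\cdot,v\omega')$. Then $\psi^t_{u,j}(0)=\psi^t_{v,j}(0)$ for all $t$. The slopes agree as well, so $u\sim_jv$.

(b). If $\pi_j(\cdot,\omega)\equiv\pi_j(\cdot,\omega')$, the constant terms give $a_{\omega_1,j}=a_{\omega'_1,j}$. Hence $\omega_1\sim_j\omega_1'$ by \eqref{ered}. Cancel this common map and repeat.

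(c). After cancelling common maps we may assume $\omega_1\not\sim_j\omega'_1$. Give the class of $\omega_1$ the translation $1$, the class of $\omega'_1$ the translation $-1$, and all other classes the translation $0$, as in \cite{S98}. The terms with $n\ge2$ in \eqref{epi} have total modulus less than $1$. So $\pi_j(t_j,\omega)>0>\pi_j(t_j,\omega')$.
\end{proof}

Fix $t$, $p$ and $q\in[0,1]$. For $x\in[0,\infty)^\Lambda$ write $x(C)=\sum_{i\in C}x_i$ and $|x|=x(\Lambda)$. For $S\subseteq[d]$ define
$$
h_S(x)=-\sum_{C\in\Lambda_S}x(C)\log\frac{x(C)}{|x|},\qquad
\chi_S(x)=-\sum_{j\in S}\sum_{i\in\Lambda}x_i\log|\lambda_{i,j}|,
$$
and
$$
D(x)=\sum_{i\in\Lambda}x_i\log\frac{x_i}{|x|\,p_i},
$$
where terms with coefficient $0$ are omitted. We abbreviate $\chi_{\{j\}}$ to $\chi_j$. These functions are continuous and positively homogeneous. By standard properties of entropy, $h_S$ is concave, $D$ is convex, and $S\mapsto h_S(x)$ is increasing and submodular with $h_\emptyset=0$.

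Fix a permutation $\sigma$. For a $d$-tuple $\bx=(x^1,\dots,x^d)$ of vectors in $[0,\infty)^\Lambda$ put
$$
E_j(\bx)=\sum_{k:\ j\in A_k}\chi_j(x^k),\qquad
\mathcal X_\sigma=\{\bx:\ E_j(\bx)=1\text{ for all }j\in[d]\}.
$$
Since
\begin{equation}\label{eproper}
E_{\sigma(d)}(\bx)\ge\chi_*\sum_k|x^k|,
\end{equation}
the set $\mathcal X_\sigma$ is compact and convex. It is non-empty if $\chi_{\sigma(1)}(p)\ge\dots\ge\chi_{\sigma(d)}(p)$, as one sees by taking multiples of $p$.

A \textit{cut} is a chain $S_1\supseteq\dots\supseteq S_d$ with $S_k\subseteq A_k$. Define
\begin{equation}\label{eH}
H_\sigma(\bx)=\min_{\text{cuts}}\ \sum_{k=1}^d\big(h_{S_k}(x^k)+\chi_{A_k\setminus S_k}(x^k)\big).
\end{equation}

\begin{definition}
Put $\Phi_\sigma(\bx)=(1-q)H_\sigma(\bx)-q\sum_kD(x^k)$, and
$$
\gamma(q)=\gamma(t,q)=\max\{\Phi_\sigma(\bx):\ \sigma\text{ a permutation of }[d],\ \bx\in\mathcal X_\sigma\}.
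$$
\end{definition}

Here is the meaning of these objects. A word is divided into $d$ stages, the $k$-th of which ends when side $\sigma(k)$ of its cylinder reaches length $\delta$. The vector $x^k$ is the type of the $k$-th stage divided by $\log(1/\delta)$. A cut describes a covering of the cylinders. In stage $k$ we record the maps on the axes in $S_k$. Once an axis has been dropped, we cover the whole of the remaining interval on that axis.

\begin{lemma}\label{lemiter}
If the family is non-degenerate, then $\gamma_m(t,q)\ge\gamma(t,q)$ for all $m$.
\end{lemma}

\begin{proof}
By non-degeneracy, two words are $\sim_S$-equivalent if and only if they are so letter by letter. For $x\ne0$ define $\tilde x$ on $\Lambda^m$ by $\tilde x_u=\frac{|x|}m\prod_{n=1}^m(x_{u_n}/|x|)$, and let $\tilde 0=0$. The values of $h_S$, $\chi_S$ and $D$ at $\tilde x$, computed for the $m$-th iterate, equal their values at $x$. Apply this to each component of a maximiser $\bx$.
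\end{proof}

\section{Closed forms}\label{sec4}

In this section we prove Theorem \ref{thmain2} and the two corollaries. Theorem \ref{thmain1} is used only for Corollary \ref{cor1}. The data $t$, $p$ and $q$ remain fixed.

\subsection{Notations and lemmas}

For $\emptyset\neq A\subseteq[d]$ and $\beta\in[q,1]^A$ let $S(v)=\{j\in A:\beta_j>v\}$, and define
\begin{equation}\label{eF}
F_A(x,\beta)=\int_q^1\big(h_{S(v)}(x)+\chi_{A\setminus S(v)}(x)\big)\,dv-qD(x).
\end{equation}
With $j_i$ and $J_i$ as in \eqref{enorm}, this equals
\begin{equation}\label{eF2}
\sum_{i=1}^n(\beta_{j_i}-q)\big(h_{J_i}(x)-h_{J_{i-1}}(x)\big)+\sum_{j\in A}(1-\beta_j)\chi_j(x)-qD(x).
\end{equation}
For $\bb\in\mathcal B_\sigma$ put $F_\sigma(\bx,\bb)=\sum_kF_{A_k}(x^k,\beta^k)$.

\begin{lemma}\label{lem41}
With the convention $\sup\emptyset=-\infty$,
$$
\sup_{\bx\in\mathcal X_\sigma}\Phi_\sigma(\bx)=\min_{\bb\in\mathcal B_\sigma}\ \sup_{\bx\in\mathcal X_\sigma}F_\sigma(\bx,\bb).
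$$
\end{lemma}

\begin{proof}
By \eqref{ebeta}, the sets $\{j\in A_k:\beta^k_j>v\}$, $k\in[d]$, form a cut for every $v$. Hence $F_\sigma(\bx,\bb)\ge\Phi_\sigma(\bx)$. Equality holds if we take a minimising cut and put $\beta^k_j=1$ on $S_k$ and $\beta^k_j=q$ elsewhere. Thus $\Phi_\sigma=\min_{\bb}F_\sigma(\cdot,\bb)$.

The function $F_\sigma$ is continuous, and it is concave in $\bx$ by \eqref{eF}. The first sum in \eqref{eF2} is the Lov\'asz extension of $S\mapsto h_S(x)$, evaluated at $(\beta_j-q)_{j\in A}$. The Lov\'asz extension of a submodular function is convex \cite{L83}, so $F_\sigma$ is convex in $\bb$. Both $\mathcal X_\sigma$ and $\mathcal B_\sigma$ are compact and convex, and the minimax theorem finishes the proof.
\end{proof}

\begin{lemma}\label{lem42}
For $\beta\in[q,1]^A$ and $s\in\R^d$,
$$
\max_{|x|=1}\Big(F_A(x,\beta)-\sum_{j\in A}s_j\chi_j(x)\Big)=\log Z_A(\beta,s).
$$
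\end{lemma}

\begin{proof}
Let $|x|=1$. The log-sum inequality gives
$$
-D(x)\le h_A(x)+\sum_{C\in\Lambda_A}x(C)\log p(C),
$$
with equality when $x$ is proportional to $p$ on each class. The other terms depend only on the masses $x(C)$, $C\in\Lambda_A$. So by \eqref{eF2} we have to maximise
\begin{equation}\label{emax}
\sum_{i=1}^n\beta_{j_i}\big(h_{J_i}(x)-h_{J_{i-1}}(x)\big)+\sum_{C\in\Lambda_A}x(C)\log z_C,
\end{equation}
where $z_C=p(C)^q\prod_{j\in A}|\lambda_{C,j}|^{s_j+\beta_j-1}$.

The difference $h_{J_i}-h_{J_{i-1}}$ is the conditional entropy of $\Lambda_{J_i}$ given $\Lambda_{J_{i-1}}$. For $b\ge0$ and a positive vector $(z_c)$, the maximum of $\sum_cy_c(\log z_c-b\log y_c)$ over probability vectors $y$ is $\log\|z\|_{\ell^{1/b}}$. Use this to optimise the conditional distributions of $\Lambda_{J_n}$ given $\Lambda_{J_{n-1}}$. The result is \eqref{emax} with $n-1$, $J_{n-1}$ and $z^{(n-1)}$ in place of $n$, $A$ and $z$. After $n$ steps we reach $\log z^{(0)}_\Lambda$.
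\end{proof}

\subsection{Proofs of Theorem \ref{thmain2} and Corollaries \ref{cor1}, \ref{cor2}}

\begin{proof}[Proof of Theorem \ref{thmain2}]
Fix $\sigma$ and $\bb\in\mathcal B_\sigma$. For $b\in\R^d$ let
$$
V(b)=\sup\{F_\sigma(\bx,\bb):\ E_j(\bx)=b_j\text{ for all }j\}\in[-\infty,\infty).
$$
This function is concave and positively homogeneous. By \eqref{eproper} it is upper semicontinuous and $V(0)=0$. Hence $V$ is the infimum of the linear functions $b\mapsto\langle s,b\rangle$ that majorise it \cite[Corollary 13.2.1]{R70}. Such a function majorises $V$ if and only if
$$
\sum_{k=1}^d\Big(F_{A_k}(x^k,\beta^k)-\sum_{j\in A_k}s_j\chi_j(x^k)\Big)\le0\qquad\text{for all }\bx.
$$
The vectors $x^k$ vary independently over a cone. So by Lemma \ref{lem42} this condition says that $Z_{A_k}(\beta^k,s)\le1$ for all $k$. Taking $b=(1,\dots,1)$ gives
$$
\sup_{\bx\in\mathcal X_\sigma}F_\sigma(\bx,\bb)=\inf\{s_1+\dots+s_d:\ Z_{A_k}(\beta^k,s)\le1\text{ for all }k\}.
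$$
Now apply Lemma \ref{lem41} and maximise over $\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Combine Proposition \ref{prop1}-(a),(b) with Theorem \ref{thmain1}-(b),(c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Here $\chi_j(x)=\alpha_j|x|$. So $\mathcal X_\sigma$ is empty unless $\alpha_{\sigma(k)}=\alpha_k$ for all $k$, and in that case it is given by $|x^k|=\ell_k$. These permutations have the same sets $A_k$ at all stages with $\ell_k>0$, so they give the same function $\Phi_\sigma$ on $\mathcal X_\sigma$. We may therefore take $\sigma=\mathrm{id}$. Apply Lemma \ref{lem41}, and evaluate each stage by Lemma \ref{lem42} with $s_j=1-\beta^k_j$.
\end{proof}

\section{A substitute for transversality}\label{sec5}

This section proves the estimate behind the lower bound in Theorem \ref{thmain1}. All random variables take finitely many values. For a random variable $Y$ we denote by $\PP[Y]$ the random variable that equals $\PP(Y=y)$ on the event $\{Y=y\}$. Similarly, $\PP[Y,Y']$ refers to the pair $(Y,Y')$.

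\subsection{Notations and lemmas}

Let $\mathcal P_K$ be the space of real polynomials of degree at most $K$, with the supremum norm $\|\cdot\|$ on $[0,1]$. The following is Zahl's theorem for a bounded subset of $\mathcal P_K$. In his terminology such a set is uniformly smooth and forbids $K$-th order tangency, because $\sum_{i\le K}|f^{(i)}(z)|$ is comparable to $\|f\|$, uniformly in $z\in[0,1]$. A closely related estimate is due to Gan, Guo and Wang \cite{GGW24}.

\begin{proposition}[{\cite[Theorem 1.7]{Z23}}]\label{propZ}
Let $K,R_0\ge1$ and $\epsilon>0$. The following holds for all sufficiently small $\delta$. Let $F\subseteq\{f\in\mathcal P_K:\|f\|\le R_0\}$ have at most $R/\delta$ elements in each $C^K$-ball of radius $R\ge\delta$. Then
$$
\int_0^1\!\!\int_\R\big(\#\{f\in F:|f(z)-y|\le\delta\}\big)^{1+1/K}\,dy\,dz\le\delta^{1-\epsilon}\,\#F.
$$
\end{proposition}

We need a version for arbitrary distributions, with no non-concentration hypothesis.

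\begin{lemma}\label{lem52}
Let $K,R_0\ge1$ and $\epsilon>0$. The following holds for all sufficiently small $\delta$. Let $W$ be any random variable. For each of its values $w$, let $g_w:[0,1]\to\R$ be continuous and let $f_w\in\mathcal P_K$ satisfy $\|f_w\|\le R_0$ and $\|g_w-f_w\|\le\delta$. Let $I_z$ be the $\delta$-mesh interval containing $g_W(z)$, and put
$$
G(w)=\sup_{R\ge\delta}\ \frac\delta R\ \PP\big(\|f_W-f_w\|\le R\big).
$$
Then
$$
\int_0^1\PP\big(\PP[I_z]>\delta^{-\epsilon}G(W)\big)\,dz\le\delta^{\epsilon/5K}.
$$
\end{lemma}

\begin{proof}
We have $\delta/2R_0\le G\le1$. So there are $O(\log(1/\delta))$ numbers $b\in\{1,\frac12,\frac14,\dots\}$ for which the event $\Omega_b=\{b/2<G(W)\le b\}$ is non-empty. Fix one, and let $\theta$ be the image of $\PP|_{\Omega_b}$ under $f_W$. A ball that meets the support of $\theta$ lies in a ball of twice the radius centred in that support. Hence
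\begin{equation}\label{efrost}
\theta(B)\le2bR/\delta\qquad\text{for every ball $B$ of radius }R\ge\delta.
\end{equation}
We claim that
\begin{equation}\label{eweight}
\int_0^1\!\!\int_\R\theta\{f:|f(z)-y|\le2\delta\}^{1+1/K}\,dy\,dz\lesssim\delta^{1-\epsilon/4K}\,b^{1/K}.
\end{equation}

Identify $\mathcal P_K$ with $\R^{K+1}$. List the atoms of $\theta$ so that those in any dyadic cube are consecutive. In this order, assign to them adjacent half-open subintervals of $[0,1)$ whose lengths are their masses. For $\xi\in[0,b)$ let $F_\xi$ be the list, with repetitions, of the atoms whose intervals contain the points $\xi,\xi+b,\xi+2b,\dots$. Then $\#F_\xi\le2/b$, and $\theta$ is the integral over $\xi\in[0,b)$ of the counting measure of $F_\xi$. A dyadic cube $Q$ contains at most $\theta(Q)/b+1$ entries of $F_\xi$. By \eqref{efrost} this is $O(R/\delta)$ if $Q$ has side $R\ge\delta$.

The list $F_\xi$ splits into $O(1)$ sets to which Proposition \ref{propZ} applies at scale $2\delta$. Indeed, let $C$ be a large integer depending on $K$. First split $F_\xi$ greedily into $O_C(1)$ sets that are $C\delta$-separated in the $C^K$ norm. Then split each of these according to the position of its entries modulo $C$. A $C^K$-ball of radius $R\geq2\delta$ now contains at most $C_1(R/C\delta+1)$ points of each part, where $C_1$ depends only on $K$. If $C>8C_1$, this is at most $R/2\delta$ for $R\ge4C_1\delta$, and smaller balls contain at most one point. Proposition \ref{propZ} and Minkowski's inequality in $\xi$ bound the left side of \eqref{eweight} by a constant times $b^{1+1/K}\cdot\delta^{1-\epsilon/4K}/b$. This proves the claim.

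For a mesh interval $I$ put $P_b(z,I)=\PP(\Omega_b\cap\{I_z=I\})$. If $g_w(z)$ and $y$ both lie in $I$, then $|f_w(z)-y|\le2\delta$. So \eqref{eweight} gives
$$
\int_0^1\mathbb E\big(1_{\Omega_b}P_b(z,I_z)^{1/K}\big)\,dz=\int_0^1\sum_IP_b(z,I)^{1+1/K}\,dz\lesssim\delta^{-\epsilon/4K}b^{1/K}.
$$
By Markov's inequality, $P_b(z,I_z)\le\delta^{-\epsilon/2}b$ on $\Omega_b\times[0,1]$ outside a set of measure $\lesssim\delta^{\epsilon/4K}$.

Next, for each $z$, the intervals $I$ with $P_b(z,I)<\delta^{\epsilon/4}\PP(I_z=I)$ have total $P_b$-mass at most $\delta^{\epsilon/4}$. Outside the two exceptional sets,
$$
\PP[I_z]\le\delta^{-3\epsilon/4}b\le2\delta^{-3\epsilon/4}G(W).
$$
Summing the exceptional measures over $b$ proves the lemma.
\end{proof}

Each point of $U_j$ has a complex neighbourhood on which all $\lambda_{i,j}$ and $a_{i,j}$ are holomorphic and bounded, with $\sup|\lambda_{i,j}|<1$. The series \eqref{epi} converges there uniformly in $(t_j,\omega)$. By Cauchy's estimates, $\pi_j(\cdot,\omega)$ is analytic and each of its partial derivatives is jointly continuous in $(t_j,\omega)$. In particular, Taylor remainders are bounded uniformly in $\omega$ on compact subsets of $U_j$.

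\begin{lemma}\label{lem53}
Assume weak non-degeneracy. Let $j\in[d]$, $m_0\ge1$, and let $B\subseteq U_j$ be a closed ball. There are $K\ge1$, $c,\rho_0>0$ and a polynomial map $\phi:[0,1]\to[0,1]^{k_j}$ such that
$$
\max_{0\le z\le1}\big|\pi_j(t_0+\rho\phi(z),u\omega)-\pi_j(t_0+\rho\phi(z),v\omega')\big|\ge c\rho^K
$$
for all $t_0\in B$, $0<\rho\le\rho_0$, $\omega,\omega'\in\Lambda^{\N}$, and all words $u\not\sim_jv$ of the same type and of length at most $m_0$.
\end{lemma}

\begin{proof}
The function $\Delta=\pi_j(\cdot,u\omega)-\pi_j(\cdot,v\omega')$ is analytic and not identically zero on the connected set $U_j$. So at each point some partial derivative of $\Delta$, possibly of order zero, does not vanish. There are finitely many pairs $u,v$, and $B\times\Lambda^{\N}\times\Lambda^{\N}$ is compact. Hence there are $K\ge1$ and $c_1>0$ such that $\max_{|\alpha|\le K}|\partial^\alpha\Delta(t_0)|\ge c_1$ in all cases.

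Let $\phi(z)=(z,z^{K+1},\dots,z^{(K+1)^{k_j-1}})$. The monomials $\phi(z)^\alpha$ with $|\alpha|\le K$ are distinct powers of $z$. Substitute $t_0+\rho\phi(z)$ into the Taylor polynomial of $\Delta$ of degree $K$ at $t_0$. The result is a polynomial in $z$ of bounded degree, with a coefficient of modulus at least $c_1\rho^K/K!$. Its maximum modulus on $[0,1]$ is therefore at least a constant times $\rho^K$, while the remainder is $O(\rho^{K+1})$.
\end{proof}

\subsection{The mass of a typical cube}

Consider a random word $W=W_1\cdots W_L$ in which each $W_l$ is a word of non-random type. For $j\in[d]$ and $0\le r\le L$, let $Y^r_j$ be the sequence of $\sim_j$-classes of $W_1,\dots,W_r$. Define non-random weights by
$$
\kappa_{r,j}(t_j)=\min\Big\{1,\ \frac{\delta}{|\lambda_{W_1\cdots W_r,j}(t_j)|}\Big\}\quad(r<L),\qquad\kappa_{L,j}(t_j)=1.
$$
Let $Q^t\in\mathcal M_\delta$ be the cube containing $\pi^t(W1^\infty)$, where $1^\infty$ is the constant sequence.

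\begin{proposition}\label{propkey}
Assume weak non-degeneracy. Let $B=B_1\times\dots\times B_d\subseteq U$ be a product of closed balls, and let $m_0\ge1$ and $\epsilon>0$. There is $\eta>0$ such that the following holds for all sufficiently small $\delta$. If $W$ is as above, with $|W_l|\le m_0$ and $L\le d\log(1/\delta)$, then
\begin{equation}\label{ekey}
\PP[Q^t]\le\delta^{-\epsilon}\max_{r\in\{0,\dots,L\}^d}\ \PP[Y_1^{r_1},\dots,Y_d^{r_d}]\prod_{j=1}^d\kappa_{r_j,j}(t_j)
\end{equation}
outside a set of pairs $(W,t)$, $t\in B$, of $\PP\times\Leb$ measure at most $\delta^\eta$.
\end{proposition}

\begin{proof}
Put $\epsilon'=\epsilon/d$ and write $Q^t=I_1(t_1)\times\dots\times I_d(t_d)$.\vspace{0.2cm}

\textit{Part I: One axis.}\vspace{0.2cm}

Fix $j$, and let $V$ be any function of $W$. We show that
\begin{equation}\label{eone}
\PP[V,I_j(t_j)]\le\delta^{-\epsilon'}\max_{0\le r\le L}\PP[V,Y^r_j]\,\kappa_{r,j}(t_j)
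\end{equation}
outside a set of pairs $(W,t_j)$, $t_j\in B_j$, of measure $\lesssim\delta^{\eta'}$. Here $\eta'>0$ and the implied constant do not depend on $W$ or $V$. The conditional law of $W$ given a value of $V$ satisfies the same hypotheses, with the same weights. So it suffices to treat constant $V$.

Take a closed ball $B_j'\subseteq U_j$ containing $B_j$ in its interior, and let $K,c,\phi$ be given by Lemma \ref{lem53} for $B'_j$. Put $\rho=\delta^{\epsilon'/3K}$. Fix $t_0\in B_j'$, and set
$$
t(z)=t_0+\rho\phi(z),\qquad g_w(z)=\pi_j(t(z),w1^\infty).
$$
Choose an integer $K'\ge3K/\epsilon'$. Let $f_w(z)$ be the Taylor polynomial of $\pi_j(\cdot,w1^\infty)$ of degree $K'$ at $t_0$, evaluated at $t(z)$. Its degree and norm are bounded independently of $\delta$, $w$ and $t_0$. For small $\delta$ we have $\|g_w-f_w\|=O(\rho^{K'+1})\le\delta$.

Write $\varrho_r(z)=|\lambda_{W_1\cdots W_r,j}(t(z))|$. The oscillation of $\log\varrho_r$ on $[0,1]$ is $O(m_0L\rho)$. So for small $\delta$ each $\varrho_r$ varies by a factor of at most $2$.

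Let $w,w'$ be values of $W$, and suppose that $l$ is the first index with $w_l\not\sim_jw'_l$. Then
$$
|g_w(z)-g_{w'}(z)|=\varrho_{l-1}(z)\,\big|\pi_j(t(z),w_l\cdots w_L1^\infty)-\pi_j(t(z),w'_l\cdots w'_L1^\infty)\big|.
$$
Lemma \ref{lem53} now gives
\begin{equation}\label{esep}
\|f_w-f_{w'}\|\ge\tfrac c2\rho^K\varrho_{l-1}(z)-2\delta\qquad\text{for every }z\in[0,1].
\end{equation}

Given $z$ and $R\ge\delta$, let $r$ be the least index in $\{0,\dots,L-1\}$ with $\frac c2\rho^K\varrho_r(z)\le3R$. If there is none, let $r=L$. By \eqref{esep}, if $\|f_w-f_{w'}\|\le R$ then $w_l\sim_jw'_l$ for all $l\le r$. In both cases we also have $\delta/R\lesssim\rho^{-K}\kappa_{r,j}(t(z))$. Therefore the function $G$ of Lemma \ref{lem52} satisfies
$$
G(W)\lesssim\delta^{-\epsilon'/3}\max_{0\le r\le L}\PP[Y^r_j]\,\kappa_{r,j}(t(z))\qquad\text{for every }z.
$$
Let $b(t_j)$ be the probability that \eqref{eone} fails at $t_j$. Lemma \ref{lem52}, applied with $\epsilon'/3$, yields $\eta'>0$ such that
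$$
\int_0^1b\big(t_0+\rho\phi(z)\big)\,dz\le\delta^{\eta'}\qquad\text{for all }t_0\in B_j'.
$$
For small $\delta$ we have $B_j\subseteq B_j'+\rho\phi(z)$ for all $z$. Integrating over $t_0\in B'_j$ gives $\int_{B_j}b\lesssim\delta^{\eta'}$, as required.\vspace{0.2cm}

\textit{Part II: All axes.}\vspace{0.2cm}

For each $j$ and each $(r_1,\dots,r_{j-1})$, apply \eqref{eone} with
$$
V=\big(Y_1^{r_1},\dots,Y_{j-1}^{r_{j-1}},\ I_{j+1}(t_{j+1}),\dots,I_d(t_d)\big).
$$
This is allowed because $V$ does not depend on $t_j$. By Fubini's theorem, all these inequalities hold together outside a set of pairs $(W,t)$ of measure $\lesssim(L+1)^d\delta^{\eta'}$. Using them for $j=1,\dots,d$ in turn replaces $I_1,\dots,I_d$ by $Y_1^{r_1},\dots,Y_d^{r_d}$. This gives \eqref{ekey}, with $\eta=\eta'/2$.
\end{proof}

\section{Proof of Theorem \ref{thmain1}}\label{sec6}

The upper bound counts words by their types, as in \cite{FW05,K23}. For the lower bound we apply Proposition \ref{propkey} to a countable collection of random words.

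\begin{proof}[Proof of Theorem \ref{thmain1}-(a)]
The $m$-th iterate generates the same measure, so we may assume $m=1$. Fix $t$, write $\mu=\mu^t$, and let $\delta=e^{-n}$.

For $\omega\in\Lambda^{\N}$ let $n_j$ be the first time at which $|\lambda_{\omega_1\cdots\omega_{n_j},j}|\le\delta$. Choose $\sigma$ with $n_{\sigma(1)}\le\dots\le n_{\sigma(d)}$. Cutting at these times writes $\omega_1\cdots\omega_{n_{\sigma(d)}}$ as $w^1\cdots w^d$. Let $y^k$ be the type of $w^k$, and put $\by=(y^1,\dots,y^d)$. Then
\begin{equation}\label{etype}
E_j(\by)=n+O(1)\qquad\text{for all }j.
\end{equation}
Only $n^{O(1)}$ pairs $(\sigma,\by)$ occur. For each of them let $\mu_{\sigma,\by}=\sum_wp_w\cdot\mu\circ\psi_w^{-1}$, summed over all $w=w^1\cdots w^d$ in which $w^k$ has type $y^k$. Then $\mu\le\sum_{\sigma,\by}\mu_{\sigma,\by}$. By the entropy bound for multinomial coefficients, $\mu_{\sigma,\by}$ has total mass at most $\exp(-\sum_kD(y^k))$.

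Take a cut $S_1\supseteq\dots\supseteq S_d$, and record for each $k$ the sequence of $\sim_{S_k}$-classes of the letters of $w^k$. There are at most $\exp(\sum_kh_{S_k}(y^k))$ records. Let $k(j)$ be the last stage with $j\in S_{k(j)}$, or $0$ if there is none. The record determines the map $\psi_{w^1\cdots w^{k(j)},j}$. By \eqref{etype}, it therefore confines the $j$-th coordinate of $\psi_w(X)$ to an interval of length
$$
\lesssim\exp\Big(-\sum_{k\le k(j)}\chi_j(y^k)\Big)\lesssim\delta\exp\Big(\sum_{k:\ j\in A_k\setminus S_k}\chi_j(y^k)\Big).
$$
Choosing the best cut, we see that the support of $\mu_{\sigma,\by}$ meets $\lesssim\exp H_\sigma(\by)$ cubes of $\mathcal M_\delta$. H\"older's inequality gives $\mathcal D^q_\delta(\mu_{\sigma,\by})\lesssim\exp\Phi_\sigma(\by)$. Hence
$$
\mathcal D^q_\delta(\mu)\le n^{O(1)}\max_{\sigma,\by}\exp\big(n\,\Phi_\sigma(\by/n)\big).
$$
By \eqref{eproper} and \eqref{etype}, the tuples $\by/n$ are bounded and their limit points lie in $\mathcal X_\sigma$. Since $\Phi_\sigma$ is continuous, $\overline\tau_\mu(q)\le\gamma(t,q)$.
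\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain1}-(b)]
In this proof $h_S$, $\chi_S$, $D$, $E_j$, $H_\sigma$ and $\Phi_\sigma$ refer to the alphabet $\Lambda^m$.\vspace{0.2cm}

\textit{Part I: The random words and the set $U^*$.}\vspace{0.2cm}

Let $m\ge1$, and let $\bx=(x^1,\dots,x^d)$ consist of vectors on $\Lambda^m$ with positive rational entries. Choose an integer $M\geq1$ for which $M\bx$ is integral. Partition $\Lambda^m$ into classes $T$ of words of the same type. There are at most $(m+1)^N$ classes, and we fix an order on them.

A \textit{round of stage $k$} is a concatenation of independent random \textit{blocks} in $\Lambda^m$. For each class $T$ in turn it has $Mx^k(T)$ blocks, each of which equals $u\in T$ with probability $x^k_u/x^k(T)$. So the type of a round is not random. For $n\ge1$ put $\delta=\delta_n=e^{-nM}$, and let
$$
W=W_1\cdots W_{dn},
$$
where the $W_l$ are independent and $W_l$ is a round of stage $k(l)=\lceil l/n\rceil$.

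Fix $\epsilon>0$ and a product of closed balls $B\subseteq U$. By Proposition \ref{propkey} and Markov's inequality, for large $n$ the set of $t\in B$ at which \eqref{ekey} fails with probability greater than $1/4$ has measure at most $4\delta_n^\eta$. This is summable in $n$. So for almost every $t\in B$,
\begin{equation}\label{egood}
\text{\eqref{ekey} holds with probability at least $3/4$ for all large $n$.}
\end{equation}
Countably many such $B$ cover $U$. Let $U^*$ be the set of $t$ that satisfy \eqref{egood} for all $m$, all $\bx$ as above and all rational $\epsilon>0$. It has full measure, and it does not depend on $p$ or $q$.

Now fix $t\in U^*$, $p$, $q\in[0,1]$, $m$ and a rational $\epsilon>0$. By slightly increasing the entries of a maximiser, we find $\sigma$ and a positive rational $\bx$ with
\begin{equation}\label{ex}
\Phi_\sigma(\bx)\ge\gamma_m(t,q)-\epsilon,\qquad1\le E_j(\bx)\le1+\epsilon\quad\text{for all }j.
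\end{equation}
Put $\zeta=N\log(m+1)\sum_k|x^k|$. By \eqref{eproper} for the $m$-th iterate,
\begin{equation}\label{ezeta}
\zeta\le(1+\epsilon)\frac{N\log(m+1)}{m\,\chi_*(t)}.
\end{equation}

\vspace{0.2cm}
\textit{Part II: Estimating the right side of \eqref{ekey}.}\vspace{0.2cm}

We first note that the $\sim_j$-class of a round determines the $\sim_j$-classes of its blocks. Let $u_1\cdots u_s\sim_jv_1\cdots v_s$ be two values of a round, so that the blocks $u_i$ and $v_i$ have the same type. Appending $1^\infty$ and using weak non-degeneracy gives $u_1\sim_jv_1$. We cancel this map and continue. The converse implication is clear.

Hence the entropy of the $\sim_S$-class of a round of stage $k$ is the sum of the entropies of the $\sim_S$-classes of its blocks. This sum is $M|x^k|$ times the conditional entropy of the $\sim_S$-class given the type, under the law $x^k/|x^k|$. It is therefore at least
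\begin{equation}\label{eent}
M\big(h_S(x^k)-N\log(m+1)\,|x^k|\big).
\end{equation}

For $r\in\{0,\dots,dn\}^d$ put $R_l=\{j:r_j\ge l\}$. The tuple $(Y_1^{r_1},\dots,Y_d^{r_d})$ records exactly the $\sim_{R_l}$-class of $W_l$ for each $l$. So $-\log\PP[Y_1^{r_1},\dots,Y_d^{r_d}]$ is a sum of $dn$ independent random variables, bounded independently of $n$. Their means are bounded below by \eqref{eent}. Apply Hoeffding's inequality and a union bound over the $(dn+1)^d$ values of $r$. With probability tending to $1$, we have for all $r$
\begin{equation}\label{eY}
-\log\PP[Y_1^{r_1},\dots,Y_d^{r_d}]\ge M\sum_{l=1}^{dn}h_{R_l}(x^{k(l)})-nM(\zeta+\epsilon).
\end{equation}

Next let $j=\sigma(k)$. By \eqref{ex},
\begin{equation}\label{eratio}
|\lambda_{W_1\cdots W_{kn},j}|=e^{-nME_j(\bx)}\in[e^{-\epsilon nM}\delta,\ \delta].
\end{equation}
It follows that
\begin{equation}\label{ekappa}
-\log\kappa_{r_j,j}\ge M\sum_{r_j<l\le kn}\chi_j(x^{k(l)})-\epsilon nM.
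\end{equation}
For $r_j\ge kn$ this holds because $\kappa_{r_j,j}\le1$.

Put $S_l=R_l\cap A_{k(l)}$. The condition $r_j<l\le kn$ in \eqref{ekappa} says that $j\in A_{k(l)}\setminus S_l$. Also $h_{R_l}\ge h_{S_l}$. Adding \eqref{eY} and the $d$ inequalities \eqref{ekappa} gives
\begin{align*}
-\log\Big(\PP[Y_1^{r_1},\dots,Y_d^{r_d}]\prod_j\kappa_{r_j,j}\Big)
\ge{}& M\sum_{l=1}^{dn}\big(h_{S_l}+\chi_{A_{k(l)}\setminus S_l}\big)(x^{k(l)})\\
&-nM\big(\zeta+(d+1)\epsilon\big).
\end{align*}
The sets $S_l$ decrease in $l$. So for each $i\in\{1,\dots,n\}$ the sets $S_i,S_{n+i},\dots,S_{(d-1)n+i}$ form a cut. By \eqref{eH}, the last sum over $l$ is at least $nH_\sigma(\bx)$. Thus, whenever \eqref{ekey} and \eqref{eY} hold,
\begin{equation}\label{ecube}
\PP[Q^t]\le b_n:=\exp\big(-nM(H_\sigma(\bx)-\zeta-(d+2)\epsilon)\big).
\end{equation}

\vspace{0.2cm}
\textit{Part III: Comparison with $\mu^t$.}\vspace{0.2cm}

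Since $p_u$ depends only on the type of $u$, we have $\log p_W=nM\sum_{k,u}x^k_u\log p_u$. Repeat the argument for \eqref{eent} and \eqref{eY}, with the blocks themselves in place of their classes. It shows that with probability tending to $1$,
$$
-\log\PP[W]\ge nM\Big(-\sum_{k,u}x^k_u\log\frac{x^k_u}{|x^k|}-\zeta-\epsilon\Big).
$$
In that case
\begin{equation}\label{ecomp}
p_W\ge c_n\,\PP[W],\qquad c_n:=\exp\Big(-nM\Big(\sum_kD(x^k)+\zeta+\epsilon\Big)\Big).
\end{equation}

Let $\Omega$ be the event that \eqref{ecube} and \eqref{ecomp} both hold. By \eqref{egood}, $\PP(\Omega)\ge1/2$ for large $n$. For $Q\in\mathcal M_\delta$ put $\nu(Q)=\PP(\Omega\cap\{Q^t=Q\})$. Then $\nu(Q)\le b_n$ and $\sum_Q\nu(Q)\ge1/2$.

By \eqref{eratio}, the set $\psi^t_W(X^t)$ has diameter $O(\delta)$. It meets $Q^t$, so it lies in $\widehat{Q^t}$, where $\widehat Q$ denotes the $O(\delta)$-neighbourhood of $Q$. All values of $W$ have the same length. So the self-affinity of $\mu^t$ and \eqref{ecomp} give $\mu^t(\widehat Q)\ge c_n\nu(Q)$. Each $\widehat Q$ meets boundedly many mesh cubes, and each mesh cube meets boundedly many $\widehat Q$. Since $0\leq q\le1$,
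$$
\mathcal D^q_\delta(\mu^t)\gtrsim\sum_{\nu(Q)>0}\mu^t(\widehat Q)^q\ge c_n^q\sum_{\nu(Q)>0}\nu(Q)^q\ge\tfrac12\,c_n^q\,b_n^{q-1}.
$$
The scales $\delta_n$ form a geometric sequence, so
$$
\underline\tau_{\mu^t}(q)\ge\Phi_\sigma(\bx)-\zeta-(d+2)\epsilon.
$$
Use \eqref{ex} and \eqref{ezeta}, and let $\epsilon\to0$. Together with (a), this gives
$$
\gamma_m(t,q)-\frac{N\log(m+1)}{m\,\chi_*(t)}\le\underline\tau_{\mu^t}(q)\le\overline\tau_{\mu^t}(q)\le\gamma_m(t,q).
$$
Letting $m\to\infty$ shows that the two spectra agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain1}-(c)]
By (b) and Lemma \ref{lemiter}, $\tau_{\mu^t}(q)=\lim_m\gamma_m(t,q)\ge\gamma(t,q)$. The reverse inequality is (a) with $m=1$.
\end{proof}

\section{Examples}\label{sec7}

We evaluate the closed form in two cases. The first compares it with a known formula, and the second shows the effect of the monotonicity in \eqref{ebeta}.\vspace{0.2cm}

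\noindent\textit{For self-similar measures on the line:}\vspace{0.2cm}

Let $d=1$ and $0<q\le1$. Define $s(r)$ by $\sum_{C}p(C)^r|\lambda_C|^{s(r)}=1$. The constraint in Theorem \ref{thmain2} is $(s_1+\beta-1)/\beta\ge s(q/\beta)$. Putting $r=q/\beta$, we get
$$
\gamma(q)=1+q\min_{q\le r\le1}\frac{s(r)-1}{r}.
$$
This is the value found by Barral and Feng \cite{BF21} under exponential separation.\vspace{0.2cm}

\noindent\textit{For a sponge in $\R^3$ with five maps:}\vspace{0.2cm}

Let $0<a<b<1/2<c<1$. Take the linear part $\mathrm{diag}(a,b,c)$ and the translations
$$
(0,0,0),\quad(0,0,1),\quad(1,0,0),\quad(1,0,1),\quad(0,1,0).
$$
On the third axis we have the overlapping system that generates Bernoulli convolutions. As $(a,b,c)$ varies, these systems lie in a scaling family that satisfies \eqref{ered}. We apply Corollary \ref{cor2} with $q=0$, where
$$
\ell_1=\frac1{\log(1/a)},\qquad\ell_2=\frac1{\log(1/b)}-\frac1{\log(1/a)}.
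$$

For $j=1,2$ we have $h_{S\cup\{j\}}(x)-h_S(x)\le|x|\log2\le\chi_j(x)$. So by \eqref{eF} we may take $\beta^k_j=1$ for these $j$. Write $\beta_k=\beta^k_3$. The three mixed norms are $2^{\beta_1+1}+1$, $2^{\beta_2}+1$ and $2^{\beta_3}$. With
$$
f_1(\beta)=\log\big((2^{\beta+1}+1)c^\beta\big),\qquad f_2(\beta)=\log\big((2^\beta+1)c^\beta\big),
$$
we obtain
$$
\gamma(0)=1+\min_{1\ge\beta_1\ge\beta_2\ge\beta_3\ge0}\big(\ell_1f_1(\beta_1)+\ell_2f_2(\beta_2)+\ell_3\beta_3\log2c\big).
$$
Since $2c>1$, the minimum has $\beta_3=0$. The functions $f_1,f_2$ are strictly convex and $f_1'>f_2'$. A minimum with $\beta_1>\beta_2$ would need $f_1'(\beta_1)\le0\le f_2'(\beta_2)$, which is impossible. Hence, for almost every $(a,b,c)$ in the above range,
$$
\dim_BX=1+\min_{0\le\beta\le1}\big(\ell_1f_1(\beta)+\ell_2f_2(\beta)\big).
$$

For $2^{-4/5}<c<2^{-1/2}$ we have $f_1'(1)>0>f_2'(0)$, so $f_1$ and $f_2$ attain their minima on $[0,1]$ at different points. The dimension is then strictly larger than $1+\ell_1\min f_1+\ell_2\min f_2$, the value obtained by treating the stages separately. The difference comes from the offsets of the first stage, which fill gaps left by the second.

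\end{document}
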